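\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amssymb}
\usepackage[colorlinks=false]{hyperref}

\title[Nondispersive decay below the conformal power]{Nondispersive decay and the threshold for blowup\\ for focusing wave equations below the conformal power}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\HH{\mathbb{H}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\X{\mathcal{X}}
\def\Y{\mathcal{Y}}
\def\bu{\mathbf{u}}
\def\hK{\widehat K}
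\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
We consider the focusing wave equation in three spatial dimensions for every power $p$ strictly between the Strauss exponent $1+\sqrt2$ and the conformal exponent $3$. We construct a positive self-similar solution without incoming radiation and prove that it is codimension-1 stable, with no symmetry assumption. More precisely, there is a $C^1$ hypersurface of compactly supported finite-energy data whose solutions converge to Lorentz boosts of this solution, and hence decay at the slow rate $t^{-2/(p-1)}$. Nearby solutions disperse on one side of the hypersurface and blow up in finite time on the other. In general the profile is not explicit, and the spectral problem is not self-adjoint. We solve this problem by showing that the logarithmic derivative of the profile is a Pick function, which leads to a Perron--Frobenius structure for the Taylor coefficients of the modes.
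\end{abstract}

\maketitle

\section{Introduction}

\noindent The subject of this paper is the focusing wave equation
\begin{equation}\label{nlw}
 \partial_t^2u-\Delta u=f(u),\qquad f(u):=|u|^{p-1}u,\qquad x\in\RR^3,
\end{equation}
which conserves the energy
\[
 \frac12\int_{\RR^3}\left(|\partial_tu|^2+|\nabla u|^2\right)dx-\frac1{p+1}\int_{\RR^3}|u|^{p+1}dx .
\]
If $p>1+\sqrt2$, small compactly supported data lead to global dispersive solutions \cite{J,GLS}, while data of negative energy lead to blowup \cite{L}. A basic problem is to describe the solutions that separate these two regimes.

For $p=3$, Bizo\'n and Zengino\u{g}lu \cite{BZ} found numerically that threshold solutions are global and decay like the explicit solution $\sqrt2/t$. Donninger and Zengino\u{g}lu \cite{DZ} proved that this decay is codimension-4 stable for hyperboloidal data. Burtscher and Donninger \cite{BD} reduced the codimension to one by allowing for Lorentz boosts, and Duyckaerts and Negro \cite{DN} found explicit finite-energy threshold solutions. These works rest on the conformal invariance of the cubic equation, and it is asked in \cite{BD} whether there are analogous results in its absence. We answer this question for all powers in the range
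\begin{equation}\label{range}
 1+\sqrt2<p<3 .
\end{equation}
We also prove that the slowly decaying solutions do separate dispersion from blowup.

\subsection*{The self-similar solution}
The obvious analogue of $\sqrt2/t$ is the solution $c_p\,t^{-2/(p-1)}$. For $p<3$ this is the wrong candidate, because it is sustained by radiation coming in from infinity (see Remark~\ref{rem:ode}). The relevant solution has to be its own retarded potential. On the light cone $\{|x|<t\}$ we write
\[
 \rho:=\sqrt{t^2-|x|^2},\qquad r:=\operatorname{artanh}\frac{|x|}{t},\qquad\text{and we set}\qquad \nu:=\frac{3-p}{p-1}.
\]

\begin{theorem}[Self-similar solution]\label{thm:profile}
Assume \eqref{range}. There is a smooth, positive, decreasing function $Q$ such that $U(t,x):=\rho^{-\frac2{p-1}}Q(r)$, extended by zero outside the light cone, satisfies
\begin{equation}\label{retarded}
 U(t,x)=\frac1{4\pi}\int_{\RR^3}\frac{U(t-|x-x'|,x')^p}{|x-x'|}\,dx' .
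\end{equation}
Moreover, $U(t,x)\simeq t^{-1}(t-|x|)^{-\nu}$ for $|x|<t$. If $1<p\le1+\sqrt2$, no positive function of this form satisfies \eqref{retarded}.
\end{theorem}

\subsection*{The decay result}
We denote by $U_a$ the Lorentz boost of $U$ with rapidity $a\in\RR^3$. Data are prescribed at $t=1$ in the space
\[
 \cH_R:=\{\bu=(u_0,u_1)\in H^1(\RR^3)\times L^2(\RR^3)\,|\,\operatorname{supp}\bu\subseteq\overline{B_R}\},\qquad 0<R<1 .
\]
Solutions are measured on the regions $H_T:=\{T<\rho<2T\}$ between two hyperboloids. By scaling,
\[
 T^{\frac{2\nu}{p+1}}\|U_a\|_{L^{p+1}(H_T)}\quad\text{is a positive constant, independent of $T$ and $a$.}
\]

\begin{theorem}[Slow decay at the threshold]\label{thm:main}
Assume \eqref{range}. There exist $\eta>0$, $R\in(0,1)$, an open set $\cU\subseteq\cH_R$ and a $C^1$ function $\Theta\colon\cU\to\RR$ with $D\Theta(\bu)\bu>0$ on $\cU$, such that
\[
 \cM:=\{\bu\in\cU\,|\,\Theta(\bu)=0\}
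\]
is a codimension-1 manifold which contains smooth data, and such that the solution $u$ of \eqref{nlw} with $(u,\partial_tu)|_{t=1}=\bu\in\cU$ behaves as follows.
\begin{enumerate}
\item If $\Theta(\bu)=0$, then $u$ exists for all $t\ge1$, and for a unique $a\in\RR^3$
\[
 T^{\frac{2\nu}{p+1}}\|u-U_a\|_{L^{p+1}(H_T)}\lesssim T^{-\eta},\qquad T\ge1 .
\]
\item If $\Theta(\bu)<0$, then $u$ exists for all $t\ge1$ and disperses, in the sense that
\[
 T^{\frac{2\nu}{p+1}}\|u\|_{L^{p+1}(H_T)}\lesssim T^{-\eta},\qquad T\ge1 .
\]
\item If $\Theta(\bu)>0$, then $u$ blows up in finite time.
\end{enumerate}
The implicit constants may depend on $\bu$.
\end{theorem}

\begin{remark}
For fixed $\delta\in(0,1)$, the cylinder $(T,2T)\times B_{(1-\delta)T}$ is covered by a bounded number of regions $H_{T'}$ with $T'\simeq T$, and $U_a\simeq T^{-2/(p-1)}$ there. Hence the solutions in (1) decay exactly like $t^{-2/(p-1)}$ in the $L^{p+1}$ mean. The estimate in (2) is the one satisfied by small solutions, see Lemmas~\ref{lem:local} and~\ref{lem:data}. Since $D\Theta(\bu)\bu>0$, varying the amplitude of any $\bu\in\cM$ produces all three behaviors.
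\end{remark}

\begin{remark}
Theorem~\ref{thm:main} describes an open piece of the threshold. We do not claim that every threshold solution converges to a boost of $\pm U$, and we do not treat $p\ge3$.
\end{remark}

\subsection*{Additional remarks}
The main difficulty is spectral. In the similarity coordinates used below, \eqref{nlw} becomes a wave equation on hyperbolic space which is damped for $p>3$, conservative for $p=3$, and \emph{antidamped} for $p<3$. This is the reverse of the situation for blowup, where $p<3$ is the range with a Lyapunov functional \cite{MZ}. In our range the profile has infinite energy and the neutral modes are scattering resonances, so self-adjointness does not exclude oscillatory instabilities. Recurrences for Taylor coefficients were used for mode stability in \cite{CDGH} and, for a threshold solution, in \cite{GSch}, but those arguments need an explicit profile. Our substitute is a positivity property of the complex extension of $Q$ (Proposition~\ref{prop:Q}). No computer assistance is used.

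The ordinary differential equation for radial self-similar solutions of \eqref{nlw} is studied in \cite{KW}. Small self-similar solutions with homogeneous data are constructed above the Strauss exponent in \cite{Pe,KNO}. Stability results for global self-similar solutions of energy-supercritical wave equations, under symmetry assumptions, were obtained recently in \cite{BoD,SSW}. The solution $U$ is the wave analogue of the Haraux--Weissler solution \cite{HW} of the semilinear heat equation, whose role as a threshold goes back to \cite{Ka}. We borrow three further ideas: the use of dispersive estimates on hyperbolic space down to the Strauss exponent \cite{T}, the comparison principle for wave equations in low dimensions \cite{Ke}, and testing against a positive eigenfunction \cite{Kap}.

\subsection*{Outline}
In Section~\ref{sec:prelim} we rewrite \eqref{nlw} as a convolution equation with a positive kernel on $\RR\times\HH$, where $\HH$ is hyperbolic space. In Section~\ref{sec:profile} we construct $Q$ and continue it to a complex strip. Section~\ref{sec:linear} shows that the linearized equation has one growing mode and three neutral modes, the latter generated by the boosts, and that everything else decays. In Section~\ref{sec:nonlinear} we obtain the stable manifold from the inverse function theorem, determine the dynamics on its two sides, and show that it meets the space of compactly supported data.

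\subsection*{Notation}
We write $A\lesssim B$ if $A\le CB$ for a constant $C$, and $A\simeq B$ if $A\lesssim B\lesssim A$. The ball of radius $R$ about the origin is $B_R$, and $w_\pm:=\max(\pm w,0)$. From now on we assume \eqref{range} and put
\[
 q:=p+1,\quad q':=\frac{p+1}p,\quad\theta:=1-\frac2q,\quad b:=(p-1)(1-\nu)=2(p-2),\quad \epsilon:=1-2\nu-\nu^2 .
\]
Then $\frac2{p-1}=1+\nu$, and \eqref{range} gives
\begin{equation}\label{exponents}
 0<\nu<\theta<\tfrac12,\qquad 2\nu<b<2,\qquad b-2\nu=(p-1)\epsilon>0 .
\end{equation}
Each of the inequalities $\nu<\theta$ and $2\nu<b$ is equivalent to $p>1+\sqrt2$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The equation in similarity coordinates}
Let $\HH:=\{\rho=1\}$ be the unit hyperboloid, with hyperbolic distance $d$. The variable $r$ is the distance from $(1,0)$. We write $\langle\cdot,\cdot\rangle$ for the bilinear integral pairing on $\HH$. Set
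\[
 (t,x)=e^\tau\xi,\qquad u(t,x)=e^{-(1+\nu)\tau}w(\tau,\xi),\qquad(\tau,\xi)\in\RR\times\HH .
\]
Then \eqref{nlw} becomes
\begin{equation}\label{weq}
 (\partial_\tau-\nu)^2w+D^2w=f(w),\qquad D^2:=-\Delta_\HH-1\ge0,
\end{equation}
and
\begin{equation}\label{measure}
 |w|^q\,d\tau\,d\xi=\rho^{2\nu}|u|^q\,dt\,dx .
\end{equation}
In these variables the retarded potential of a source $F$ is
\[
 (K*F)(\tau):=\int_0^\infty K(\sigma)F(\tau-\sigma)\,d\sigma,\qquad K(\sigma):=e^{\nu\sigma}S(\sigma),\qquad S(\sigma):=\frac{\sin\sigma D}{D}.
\]
The operator $S(\sigma)$ has the positive symmetric kernel $\delta(\sigma-d)/(4\pi\sinh d)$. We therefore study
\begin{equation}\label{inteq}
 w=h+K*f(w)
\end{equation}
for a given function $h$, which is allowed to be more general than a free wave.

\subsection{The free evolution}
The following estimate is of the kind proved in \cite{T}. We include the short proof available in three dimensions.

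\begin{lemma}\label{lem:K}
Let $0<2\eta<\theta-\nu$. The operators $K(\tau)\colon L^{q'}(\HH)\to L^q(\HH)$ are norm continuous in $\tau>0$, and
\[
 \|K(\tau)\|_{L^{q'}\to L^q}\lesssim\tau^{-\frac12}e^{-2\eta\tau}.
\]
If $V\in L^{q/(p-1)}(\HH)$, then $K(\tau)V$ is compact on $L^q(\HH)$.
\end{lemma}

\begin{proof}
Fix an even $\varphi\in C_c^\infty(-1,1)$ with integral one. For $0<\delta\le\delta_\tau:=\frac12\min(\tau,1)$, the operator
\[
 S_\delta(\tau):=\int\varphi(\sigma)S(\tau+\delta\sigma)\,d\sigma=\widehat\varphi(\delta D)S(\tau)
\]
has the kernel $\varphi((d-\tau)/\delta)/(4\pi\delta\sinh d)$. Thus $\|S_\delta\|_{L^1\to L^\infty}\lesssim(\delta\sinh\tau)^{-1}$. The spectral theorem gives $\|S_\delta\|_{L^2\to L^2}\lesssim\tau$ and $\|S_\delta-S_{\delta/2}\|_{L^2\to L^2}\lesssim\delta$. By interpolation,
\[
 \|S_{\delta_\tau}\|_{L^{q'}\to L^q}\lesssim\tau^{1-\theta}(\delta_\tau\sinh\tau)^{-\theta},\qquad
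 \|S_\delta-S_{\delta/2}\|_{L^{q'}\to L^q}\lesssim\delta^{1-2\theta}(\sinh\tau)^{-\theta}.
\]
Since $\theta<\frac12$, we may sum over dyadic $\delta$. This gives the bound, and shows that $S_\delta\to S$ in norm, locally uniformly in $\tau$. Continuity follows. So does compactness, since $S_\delta(\tau)V$ has a continuous, compactly supported kernel when $V\in C_c(\HH)$.
\end{proof}

We fix such an $\eta$, to be decreased once in Section~\ref{ssec:growth}. Let $C_j:=[j,j+1]\times\HH$. Since $q<4$, the norm of $K$ lies in $L^{q/2}(0,\infty)$. By Young's inequality, $K*$ maps $L^{q'}(\RR\times\HH)$ boundedly into $L^q(\RR\times\HH)$, and
\begin{equation}\label{slab}
 \|K*F\|_{L^q(C_j)}\lesssim\sum_{i\le j}e^{-2\eta(j-i)}\|F\|_{L^{q'}(C_i)} .
\end{equation}

\begin{definition}[Function spaces]
Let $L^q_T:=L^q((-\infty,T)\times\HH)$. A solution of \eqref{inteq} is \emph{global} if it lies in $L^q_T$ for every $T\in\RR$. For $\gamma\in\RR$, let $\Y_\gamma$ be the space of functions that vanish for $\tau<0$ and satisfy
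\[
 \|w\|_\gamma:=\sup_{j\ge0}e^{-\gamma j}\|w\|_{L^q(C_j)}<\infty .
\]
Finally, $\X$ is the space with the norm $\|h\|_{L^q_0}+\|1_{\{\tau\ge0\}}h\|_{-\eta}$.
\end{definition}

\subsection{Local theory and comparison}

\begin{lemma}\label{lem:local}
Let $T\in\RR$.
\begin{enumerate}
\item If $P\in L^{q/(p-1)}((-\infty,T)\times\HH)$, then $v\mapsto v-K*(Pv)$ is invertible on $L^q_T$. If $P\ge0$, the inverse preserves positivity.
\item Equation \eqref{inteq} has at most one solution in $L^q_T$. The set of $h\in L^q_T$ for which it has one is open, and on this set $h\mapsto w$ is $C^1$.
\item If $h_1\le h\le h_2$ and $h_1,h_2$ have solutions $w_1,w_2\in L^q_T$, then $h$ has a solution $w$, and $w_1\le w\le w_2$.
\item If $h\in\Y_{-\eta}$ is small, there is a global solution with $\|w\|_{-\eta}\le2\|h\|_{-\eta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), divide $(-\infty,T)$ into finitely many intervals on which $P$ has small norm, and solve successively by Neumann series. The difference of two solutions of \eqref{inteq} solves a linear equation as in (1), with $P\ge0$ because $f$ is increasing. This gives uniqueness and $w_1\le w_2$. The rest of (2) is the inverse function theorem. The iterates of $w\mapsto h+K*f(w)$ starting from $w_1$ increase and stay below $w_2$, which proves (3). Statement (4) follows from \eqref{slab} by contraction.
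\end{proof}

For $\bu\in\cH_R$, let $h[\bu]$ be the free wave with data $\bu$ at $t=1$, multiplied by $1_{\{t\ge1\}}$ and written in similarity variables.

\begin{lemma}\label{lem:data}
The linear map $\bu\mapsto h[\bu]$ is bounded from $\cH_R$ to $\X$. The $H^1\times L^2$ solution of \eqref{nlw} with data $\bu$ exists for all $t\ge1$ if and only if \eqref{inteq} with $h=h[\bu]$ has a global solution, and then the two coincide.
\end{lemma}

\begin{proof}
Let $u_L$ be the free wave, and let $\chi(t)$ be a smooth function which is $0$ for $t\le1$ and $1$ for $t\ge2$. Then $1_{\{t\ge1\}}(1-\chi)u_L$ lies in $L^q$, and $\chi u_L$ is the retarded potential of $\chi''u_L+2\chi'\partial_tu_L\in L^2$. Both this source and $1_{\{t\ge1\}}(1-\chi)u_L$ have compact support in the open light cone. So the first claim follows from \eqref{slab}.

The solution $u$ is supported in $\{t-|x|\ge1-R\}$, and the part of this set where $\tau<T$ is bounded. Hence a global $u$ gives a global solution of \eqref{inteq}. Conversely, let $w$ be global and suppose that the maximal time $t_+$ of $u$ is finite. For $t_1<t_+$, the difference $v$ of the two solutions, restricted to $\{t<t_1\}$, satisfies $|v|\le K*(P|v|)$ with $P\ge0$ as in Lemma~\ref{lem:local}(1). Thus $v=0$, and $u\in L^q([1,t_+)\times\RR^3)$. By conservation of energy, $\|(u,\partial_tu)(t)\|^2_{H^1\times L^2}$ is then integrable on $[1,t_+)$. However, the local existence theory based on $\|f(u)\|_{L^2}\lesssim\|u\|_{H^1}^p$ bounds this function below by $c\,(t_+-t)^{-2/(p-1)}$ near $t_+$. This is a contradiction, since $p<3$.
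\end{proof}

\subsection{The radiation condition}
For $\Re\lambda>-2\eta$, let $\hK(\lambda):=\int_0^\infty e^{-\lambda\tau}K(\tau)\,d\tau$. This is a holomorphic family of bounded operators from $L^{q'}(\HH)$ to $L^q(\HH)$, with kernel
\begin{equation}\label{kernel}
 \frac{e^{-\kappa d}}{4\pi\sinh d},\qquad\kappa:=\lambda-\nu .
\end{equation}

\begin{lemma}\label{lem:rad}
Let $0\le\Re\lambda\le\nu$, let $Y$ be a spherical harmonic of degree $\ell$, and put $L:=\ell(\ell+1)$. If $F=G(r)Y/\sinh r$ lies in $L^{q'}(\HH)$, then $\hK(\lambda)F=Z(r)Y/\sinh r$, where
\begin{equation}\label{rad}
 Z'(r)+\kappa Z(r)=\int_r^\infty e^{\kappa(r-s)}\Big(G(s)-\frac{L\,Z(s)}{\sinh^2s}\Big)ds .
\end{equation}
\end{lemma}

\begin{proof}
We have $-Z''+(\kappa^2+L\sinh^{-2}r)Z=G$. So \eqref{rad} says that $e^{-\kappa r}(Z'+\kappa Z)\to0$ as $r\to\infty$. If $G$ has compact support, then by \eqref{kernel} $e^{\kappa r}Z$ is an analytic function of $e^{-2r}$ for large $r$. Hence $e^{-\kappa r}(Z'+\kappa Z)=O(e^{(2\nu-2)r})$. In general, $G\sinh^\theta r\in L^{q'}(dr)$ and $Z\sinh^{-\theta}r\in L^q(dr)$. Since $\nu<\theta<\frac12$, the right hand side of \eqref{rad} depends continuously on $F$, and the claim follows by density.
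\end{proof}

\section{The self-similar profile}\label{sec:profile}

Equation \eqref{retarded} is equivalent to $Q=\hK(0)Q^p$. Let $\Sigma:=\{r\in\CC\,|\,|\Im r|\le\frac\pi2\}$.

\subsection{Construction and complex extension}

\begin{proposition}\label{prop:Q}
There is a smooth radial function $Q\simeq e^{-(1-\nu)r}$ on $\HH$ with $Q=\hK(0)Q^p$, such that
\[
 W:=Q\sinh r,\qquad V:=Q^{p-1},\qquad m:=-Q'/Q
\]
have the following properties. First,
\begin{equation}\label{W}
 W''=(\nu^2-V)W,\qquad W'(r)-\nu W(r)=\int_r^\infty e^{\nu(s-r)}V(s)W(s)\,ds .
\end{equation}
Second, $V$ and $m$ extend holomorphically to a neighborhood of $\Sigma$. On $\Sigma$ we have $|V|\lesssim e^{-b|\Re r|}$ and $|m|\lesssim1$, and $\Im m>0$ on the line $\Im r=\frac\pi2$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Shooting.}
In this proof we let $Q$ depend on a parameter $\beta\ge0$. It is the regular solution of
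\[
 Q''+2\coth r\,Q'+(1-\nu^2)Q+\beta f(Q)=0,\qquad Q(0)=1,
\]
and $V:=\beta|Q|^{p-1}$. Near $r=0$ it is analytic and even. The function $W$ satisfies the first equation in \eqref{W}. Put
\[
 y:=e^{-\nu r}W,\qquad J:=e^{2\nu r}y'=e^{\nu r}(W'-\nu W),\qquad\text{so that}\qquad J(0)=1,\quad J'=-e^{2\nu r}Vy .
\]
As long as $J\ge0$, we have $0<W\le\nu^{-1}\sinh\nu r$, and hence $0\le-J'\lesssim\beta e^{(2\nu-b)r}$. This bound is integrable by \eqref{exponents}. Therefore the set of $\beta$ with $\inf J>0$ is open in $[0,\infty)$, and it contains $0$. It does not contain large $\beta$. Indeed, $Q(\beta^{-1/2}\,\cdot)$ converges as $\beta\to\infty$ to the Lane--Emden function of index $p$, which changes sign because $p<5$.

Let $\beta_*>0$ be the smallest parameter outside this set. For $\beta\in[0,\beta_*]$, the limits $y_\infty>0$ and $J_\infty\ge0$ at $r=\infty$ exist. For $\beta=\beta_*$ we have $J_\infty=0$, which is the second equation in \eqref{W}. The desired profile is $\beta_*^{1/(p-1)}Q$. It lies in $L^q(\HH)$ because $\nu<\theta$. By \eqref{W} and Lemma~\ref{lem:rad}, it differs from its image under $Q\mapsto\hK(0)Q^p$ by a multiple of $e^{\nu r}/\sinh r$. This multiple is zero, as the difference lies in $L^q$ and $q>3$.

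\medskip
\textbf{Step 2. An identity on the boundary of the strip.}
Let $\beta\in[0,\beta_*]$. The function $y$ solves
\[
 y''+2\nu y'=-\beta\Big(\frac{e^{\nu r}}{\sinh r}\Big)^{p-1}y^p ,
\]
and for real $s\ge1$ we have $y(s)\simeq1$ and $0\le y'(s)\le e^{-2\nu s}$. The coefficient on the right is $O(e^{-bs})$ on the disc $|r-s|\le2$. So for large $s$, Picard iteration extends $y$ holomorphically to this disc, with $y=y_\infty+o(1)$ and $J=J_\infty+o(1)$ as $s\to\infty$. All of this is uniform in $\beta$. In particular,
\begin{equation}\label{asy}
 \log Q=-(1-\nu)r+\log(2y_\infty)+o(1),\qquad m=1-\nu+o(1)\qquad(r\in\Sigma,\ \Re r\to\infty).
\end{equation}

Suppose now that $\log Q$ extends holomorphically to a neighborhood of $\Sigma$, and put
\[
 \chi(s):=-\Im\log Q(s+\tfrac{i\pi}2),\qquad s\in\RR .
\]
This function is odd, and it tends to $(1-\nu)\frac\pi2$ as $s\to\infty$. On the line $\Im r=\frac\pi2$ the function $\coth r$ is real, so that
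\[
 \Im(\overline WW')=-|W|^2\chi',\qquad\frac d{ds}\Im(\overline WW')=-|W|^2\Im V=|W|^2|V|\sin((p-1)\chi).
\]
Moreover, $\Im(\overline WW')=\Im(e^{-i\nu\pi}\overline yJ)$ on this line. Hence
\begin{equation}\label{current}
 |W|^2\chi'(s)=y_\infty J_\infty\sin\nu\pi+\int_s^\infty|W|^2|V|\sin((p-1)\chi)\,ds' .
\end{equation}
The limit of $(p-1)\chi$ is $\frac{b\pi}2\in(0,\pi)$, and $\beta$ and $J_\infty$ do not both vanish. We conclude:
\begin{equation}\label{improve}
 \text{if }\ 0\le(p-1)\chi\le\pi\ \text{ on }[0,\infty),\quad\text{then }\ \chi'>0\ \text{ on }\RR .
\end{equation}

\medskip
\textbf{Step 3. A continuity argument.}
Call $\beta\in[0,\beta_*]$ \emph{good} if $\log Q$ extends holomorphically to a neighborhood of $\Sigma$ and $\chi'>0$ on $\RR$. For $\beta=0$ we have $Q=\sinh(\nu r)/(\nu\sinh r)$, so $0$ is good by \eqref{current}.

The set of good parameters is open. Indeed, the extension persists under small changes of $\beta$, by continuous dependence on compact sets and by Step~2. The function $\chi$ changes little in $C^1$ on compact intervals, and it is uniformly close to its limit outside them. Since $\chi(0)=0$, the hypothesis of \eqref{improve} persists.

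To see that the set is closed, we prove bounds which are uniform for good $\beta$ and for $s$ in a compact set. Write $r=s+i\vartheta$ with $0\le\vartheta<\frac\pi2$, and $\delta:=\frac\pi2-\vartheta$. The harmonic function $\Im\log Q$ is bounded on $\Sigma$, so $|\Im\log Q|\le(1-\nu)\frac\pi2$ by the maximum principle. Thus $Q^{\pm1/(1-\nu)}$ have nonnegative real part. The Herglotz representation on the disc of radius $\frac\pi2$ about $s$ gives
\begin{equation}\label{herglotz}
 \delta^{1-\nu}\lesssim|Q(r)|\lesssim\delta^{-(1-\nu)},\qquad\text{and so}\qquad|V(r)|\lesssim\delta^{-b}.
\end{equation}
By \eqref{W},
\[
 W(s+i\vartheta)=W(s)+i\vartheta W'(s)-\int_0^\vartheta(\vartheta-\vartheta')\,[(\nu^2-V)W](s+i\vartheta')\,d\vartheta' .
\]
Since $b<2$, the function $\delta^{1-b}$ is integrable, and Gronwall's inequality bounds $W$ up to the boundary. This bounds $Q$ and $V$, and then $W'$ and $Q'$, near the boundary. Now fix $\delta_0$ so small that the lower bound $c\,\delta_0^{1-\nu}$ from \eqref{herglotz} exceeds $2\delta_0\sup|Q'|$. It follows that $|Q|\ge\frac c2\delta_0^{1-\nu}$ for $\delta\le\delta_0$. By Cauchy's existence theorem, $\log Q$ extends with uniform bounds to discs of uniform radius about the boundary points. Therefore a limit of good parameters has the required extension and satisfies $\chi'\ge0$. By \eqref{improve} it is good.

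Hence $\beta_*$ is good. Since $\Im m=\chi'$ on the line $\Im r=\frac\pi2$, the proposition follows from \eqref{asy}.
\end{proof}

The map
\[
 \zeta:=1-e^{-2r}=\frac{2|x|}{t+|x|}
\]
sends the interior of $\Sigma$ conformally onto $\CC\setminus[1,\infty)$, and the line $\Im r=\frac\pi2$ to the upper side of the cut.

\begin{corollary}\label{cor:Q}
For $r>0$ we have $m'>0$, $0<m<1-\nu$ and
\begin{equation}\label{Vbound}
 \frac{V}{(p-1)\epsilon}\le\frac{W'}W-\nu<\frac{2\nu}{e^{2\nu r}-1}.
\end{equation}
Moreover, for $|\zeta|<1$,
\begin{equation}\label{M}
 M:=\frac V{4(1-\zeta)}=\sum_{n\ge0}M_n\zeta^n\qquad\text{with }M_n>0\text{ for all }n .
\end{equation}
\end{corollary}

\begin{proof}
As a function of $\zeta$, $m$ is bounded and holomorphic off the cut, and it vanishes at $0$. Deforming the contour in Cauchy's formula gives $m=\sum_{n\ge1}m_n\zeta^n$ with
\[
 m_n=\frac1\pi\int_1^\infty\Im m(\zeta+i0)\,\zeta^{-n-1}d\zeta>0 .
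\]
Since $m\to1-\nu$ as $r\to\infty$, we have $\sum m_n=1-\nu$. This proves the claims on $m$. Next,
\[
 \frac{d}{d\zeta}\log M=\frac{1-\frac{p-1}2m}{1-\zeta}=\sum_{n\ge0}\Big(1-\frac{p-1}2\sum_{k\le n}m_k\Big)\zeta^n .
\]
These coefficients are at least $1-\frac b2>0$, and \eqref{M} follows by exponentiation.

The functions $e^{br}V$ and $e^{-\nu r}W$ are increasing, so \eqref{W} gives $W'-\nu W\ge VW/(b-2\nu)$. This is the first inequality in \eqref{Vbound}. The second one says that $W'/W<\nu\coth\nu r$. It holds because $W'\sinh\nu r-\nu W\cosh\nu r$ vanishes at $0$ and has derivative $-VW\sinh\nu r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
The existence statement follows from Proposition~\ref{prop:Q} and Corollary~\ref{cor:Q}, since $t\pm|x|=\rho e^{\pm r}$. For any $p>1$, a positive solution of \eqref{retarded} satisfies $Q\gtrsim e^{-(1-\nu)r}$ for large $r$, by \eqref{kernel}. Inserting this bound into the equation gives a divergent integral if $(1-\nu)(p+1)\le2$, that is, if $p\le1+\sqrt2$.
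\end{proof}

\begin{remark}\label{rem:ode}
The solution $c_p\,t^{-2/(p-1)}$ has the profile $c_p\cosh^{-1-\nu}r$. For $p<3$ this violates the lower bound just mentioned, so it does not satisfy \eqref{retarded}.
\end{remark}

\begin{remark}
Only the properties in Proposition~\ref{prop:Q} are used below. For $p=\frac52$ they hold with $V=\frac19\cosh^{-2}\frac r2$ and $m=\frac23\tanh\frac r2$. Theorem~\ref{thm:main} thus applies to the explicit solution $U=\big(\frac92\rho(\rho+t)\big)^{-2/3}$; compare the closed-form solutions of Anco and Liu \cite{AL}.
\end{remark}

\subsection{The 3-parameter family of boosts}
The solution $U_a$ has the profile $Q_a(\xi):=Q(d(\xi,\xi_a))$, where $\xi_a:=(\cosh|a|,\frac a{|a|}\sinh|a|)$. Since $|Q'|\le Q$, the map $a\mapsto Q_a$ is $C^1$ with values in $L^q(\HH)$. It is injective because $Q$ is strictly decreasing. Differentiating $Q_a=\hK(0)Q_a^p$ at $a=0$, we obtain
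\begin{equation}\label{boost}
 \phi_j=p\hK(0)V\phi_j,\qquad\phi_j:=\partial_{a^j}Q_a|_{a=0}=mQ\,\frac{x^j}{|x|},\qquad j\in\{1,2,3\}.
\end{equation}

\section{The linearized evolution}\label{sec:linear}

The linearization of \eqref{inteq} at $Q$ is the operator
\[
 \cL z:=z-K*(pVz).
\]
We replace $p$ by a coupling constant $g\in[1,p]$, and call $\lambda$ a \emph{characteristic value} for $g$ if
\begin{equation}\label{mode}
 \phi=g\hK(\lambda)V\phi
\end{equation}
has a nonzero solution in $L^q(\HH)$. By Lemma~\ref{lem:K} and the Riemann--Lebesgue lemma, $\hK(\lambda)V$ is compact, and its norm tends to zero as $|\lambda|\to\infty$ in $\{\Re\lambda\ge-\eta\}$. Hence this half plane contains finitely many characteristic values, and they are the poles of $(I-g\hK(\lambda)V)^{-1}$.

We use two facts from \cite{GS}. First, the total multiplicity of the characteristic values inside a contour is constant in $g$ as long as none lies on the contour. Second, if the form $\langle V\phi,\hK'(\lambda)V\tilde\phi\rangle$ is nondegenerate on the solution space of \eqref{mode}, then the pole is simple and the multiplicity is the dimension of this space. Here we have used that, by the symmetry of \eqref{kernel}, the adjoint equation is solved by the functions $V\phi$.

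\begin{proposition}[Mode stability]\label{prop:spec}
For $g=p$, the characteristic values with $\Re\lambda\ge0$ are $0$ and one real number $\lambda_0>0$. Both are simple poles. The solution space of \eqref{mode} is spanned by $\phi_1,\phi_2,\phi_3$ for $\lambda=0$, and by a positive function $\phi_0$ for $\lambda=\lambda_0$.
\end{proposition}

We shall deform $g$ from $1$ to $p$, so the main task is to examine $\lambda=i\omega$ with $\omega\in\RR$. By rotation invariance it suffices to consider solutions $\phi=Z(r)Y/\sinh r$ of \eqref{mode}, where $Y$ has degree $\ell$. Put $\kappa=-\nu+i\omega$, $L=\ell(\ell+1)$ and $y:=e^{\kappa r}Z$. Then
\begin{equation}\label{yeq}
 y''-2\kappa y'+\Big(gV-\frac L{\sinh^2r}\Big)y=0 .
\end{equation}
By elliptic regularity $\phi$ is smooth, so $y$ vanishes exactly to order $\ell+1$ at $0$. For large $r$ we have $Z''=(\kappa^2+O(e^{-br}))Z$, whence $Z=O(e^{\nu r})$. Lemma~\ref{lem:rad} then gives
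\begin{equation}\label{ybc}
 y=O(1),\qquad y'=O(e^{-br})\qquad(r\to\infty).
\end{equation}
All boundary terms at infinity that are dropped below vanish because of \eqref{ybc} and $2\nu<b$.

\subsection{Spectral analysis for nonradial modes}

\begin{lemma}\label{lem:nonradial}
Let $g\in[1,p]$ and $\ell\ge1$. If \eqref{mode} has a nonzero solution of degree $\ell$ for $\lambda=i\omega$, then $\ell=1$, $\omega=0$ and $g=p$.
\end{lemma}

\begin{proof}
\textbf{Step 1. The recurrence.}
We have $\partial_r=2(1-\zeta)\partial_\zeta$ and $\sinh^{-2}r=4(1-\zeta)\zeta^{-2}$. Dividing \eqref{yeq} by $4(1-\zeta)$ gives
\[
 (1-\zeta)y_{\zeta\zeta}-(1+\kappa)y_\zeta-L\zeta^{-2}y+gMy=0 .
\]
By Proposition~\ref{prop:Q}, $y$ is holomorphic on $\CC\setminus[1,\infty)$. Write $y=\sum y_n\zeta^n$, where $y_n=0$ for $n\le\ell$ and $y_{\ell+1}\neq0$. Comparing the coefficients of $\zeta^{n-1}$, we find
\begin{equation}\label{rec}
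 n(n+\kappa)y_n=\big(n(n+1)-L\big)y_{n+1}+g\sum_{k<n}M_{n-1-k}\,y_k .
\end{equation}
For $n\ge\ell$, all coefficients on the right are nonnegative by \eqref{M}. Since $|n+\kappa|\ge n-\nu$, $L\ge2$ and $g\le p$, it follows that
\begin{equation}\label{defect}
 e_n:=\big(n(n+1)-2\big)|y_{n+1}|+p\sum_{k<n}M_{n-1-k}|y_k|-n(n-\nu)|y_n|\ge0\qquad(n\ge1).
\end{equation}

\medskip
\textbf{Step 2. The majorant satisfies the radiation condition.}
Integrating \eqref{yeq} along vertical segments shows that \eqref{ybc} holds uniformly in $\Sigma$ as $\Re r\to\infty$. Thus $y_\zeta=O(|1-\zeta|^{b/2-1})$ as $\zeta\to1$ in the cut plane. A function which is holomorphic in the cut plane and $O(|1-\zeta|^{-c})$ near $1$ has Taylor coefficients $O(n^{c-1})$ \cite{FO}. Hence $ny_n=O(n^{-b/2})$. Consequently, the function
\[
 \tilde y:=\sum|y_n|\zeta^n
\]
satisfies $\tilde y_\zeta=O((1-\zeta)^{b/2-1})$ on $[0,1)$. In other words, $\tilde y$ obeys \eqref{ybc}.

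\medskip
\textbf{Step 3. Comparison with the boost mode.}
By the computation in Step~1,
\[
 \tilde y''+2\nu\tilde y'+\Big(pV-\frac2{\sinh^2r}\Big)\tilde y=4(1-\zeta)\sum_{n\ge1}e_n\zeta^{n-1}=:E\ge0 .
\]
By \eqref{boost}, the positive function $y_*:=e^{-\nu r}mW$ solves the corresponding homogeneous equation and obeys \eqref{ybc}. Therefore
\[
 \int_0^\infty e^{2\nu r}y_*E\,dr=\Big[e^{2\nu r}(y_*\tilde y'-y_*'\tilde y)\Big]_0^\infty=0,
\]
and all $e_n$ vanish. For $n=\ell+1$ the sum in \eqref{rec} is zero. So $y_{\ell+2}\ne0$ and
\[
 0=e_{n}=(L-2)|y_{n+1}|+n\big(|n+\kappa|-(n-\nu)\big)|y_n| .
\]
This forces $\ell=1$ and $\omega=0$. Finally, $0=e_{\ell+2}\ge(p-g)M_0|y_{\ell+1}|$ gives $g=p$.
\end{proof}

\begin{lemma}\label{lem:drag}
There is $c>0$ such that $\langle V\phi_i,\hK'(0)V\phi_j\rangle=-c\,\delta_{ij}$ for $i,j\in\{1,2,3\}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:rad} with $F=pV\phi_j$, so that $G=pVmW$, and with real $\lambda\in[0,\nu]$. Call the result $Z_\lambda$, and put $A_\lambda:=Z_\lambda'+\kappa Z_\lambda$. Since $|F|\le pQ^p$, we have $|Z_\lambda|\lesssim W$. By \eqref{rad}, $A_\lambda=O(e^{(\nu-b)r})$ at infinity and $A_\lambda=O(|\log r|)$ at zero, uniformly in $\lambda$. The equation for $Z_\lambda$ gives
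\[
 (Z_0A_\lambda-Z_\lambda A_0)'=G(Z_\lambda-Z_0)+\lambda(Z_0A_\lambda+Z_\lambda A_0).
\]
We integrate, divide by $\lambda$ and let $\lambda\downarrow0$, and obtain
\[
 \int_0^\infty G\,\partial_\lambda Z_\lambda|_{\lambda=0}\,dr=-2\int_0^\infty Z_0A_0\,dr .
\]
This is negative, since $Z_0=mW>0$ and $A_0=m'W+m(W'-\nu W)>0$. The off-diagonal entries vanish by symmetry.
\end{proof}

\subsection{Spectral analysis for radial modes}
The radial sector contains the unstable mode, so the preceding comparison does not apply. We use multiplier identities instead.

\begin{lemma}\label{lem:radial0}
For $g\in(1,p]$ and $\lambda=0$, equation \eqref{mode} has no nonzero radial solution.
\end{lemma}

\begin{proof}
Otherwise $\psi:=Z/W$ is bounded, and we may assume that it is real with $\psi(0)=1$. The function $\Pi:=W^2\psi'$ vanishes at $0$ and at infinity, and $\Pi'=-(g-1)VW^2\psi$. Hence $\Pi<0$ on a maximal interval $(0,r_0)$, with $0<r_0\le\infty$. From $m'=m^2-2m\coth r+1-\nu^2+V$ we get
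\[
 (mVW^2)'=\Xi\,VW^2,\qquad\Xi:=1-\nu^2+V-pm^2 .
\]
So $H:=(g-1)mVW^2\psi+\Xi\,\Pi$ satisfies $H(0)=0$ and
\[
 H'=-\big((p-g)V+2pm'\big)m\,\Pi>0\qquad\text{on }(0,r_0).
\]
If $r_0=\infty$, this contradicts $H(\infty)=0$. If $r_0<\infty$, then $\Pi(r_0)=0$ and $\Pi'(r_0)\ge0$. Thus $\psi(r_0)\le0$ and $H(r_0)\le0$, again a contradiction.
\end{proof}

\begin{lemma}\label{lem:radial}
For $g\in[1,p]$ and $\lambda=i\omega\neq0$, equation \eqref{mode} has no nonzero radial solution.
\end{lemma}

\begin{proof}
\textbf{Step 1. A family of identities.}
Suppose there is such a solution. By \eqref{yeq} with $L=0$,
\[
 \big(e^{2\nu r}\Im(\overline yy')\big)'=\omega e^{2\nu r}(|y|^2)',\qquad\big(e^{4\nu r}|y'|^2\big)'=-gVe^{4\nu r}(|y|^2)' .
\]
The first identity gives $\int_0^\infty e^{2\nu r}(|y|^2)'dr=0$. Put $s:=e^{-2\nu r}$, and multiply the second identity by
\[
 \Gamma_k:=\frac{s(1-s)^k}{gV},\qquad k\in\{1,2\}.
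\]
Integrating by parts and combining the results, we obtain
\begin{equation}\label{multiplier}
 \int_0^\infty\frac{1-(1-s)^k}{s}\,(|y|^2)'\,dr+\int_0^\infty\frac{\Gamma_k'}{\Gamma_k}\,\frac{(1-s)^k}{gVs}\,|y'|^2\,dr=0 .
\end{equation}
Let $z:=e^{2r}$ and $\alpha:=\frac{2\nu s}{1-s}=\frac{2\nu}{z^\nu-1}$. By \eqref{Vbound}, $m=\coth r-W'/W>\coth r-\nu-\alpha$. Hence
\begin{equation}\label{Gamma}
 \frac{\Gamma_k'}{\Gamma_k}=k\alpha-2\nu+(p-1)m>(k+1-p)\alpha+(p-1)\Big(\epsilon+\frac2{z-1}\Big).
\end{equation}
We show that the left hand side of \eqref{multiplier} is positive for a suitable $k$.

\medskip
\textbf{Step 2. The case $\nu\le\frac25$.}
Take $k=1$. The first integral equals $|y(\infty)|^2$, so it suffices to prove $\Gamma_1'>0$. Since $\frac{p-2}{p-1}=\frac{1-\nu}2$, this follows from \eqref{Gamma} if
\begin{equation}\label{elementary}
 \frac{z^\nu-1}\nu\Big(\frac\epsilon{1-\nu}+\frac2{(1-\nu)(z-1)}\Big)\ge1\qquad(z>1).
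\end{equation}
The factor $\frac{z^\nu-1}\nu$ increases with $\nu$. The number $\frac\epsilon{1-\nu}$ decreases with $\nu$, and equals $\frac13$ at $\nu=\frac13$ and $\frac1{15}$ at $\nu=\frac25$.

For $\nu\le\frac13$, the left hand side of \eqref{elementary} is therefore at least $(\frac13+\frac2{z-1})\log z$. So we need $\log z\ge\frac{3(z-1)}{z+5}$, which follows by differentiation from $(z+5)^2\ge18z$.

For $\frac13\le\nu\le\frac25$ and $c:=z^{1/3}$, the left hand side is at least
\[
 3(c-1)\Big(\frac1{15}+\frac3{c^3-1}\Big)=1+\frac{(c-4)^2(c+3)+3(c-3)}{5(c^2+c+1)} .
\]
The numerator is nonnegative. This is clear for $c\ge3$, and for $1\le c\le3$ we have $(c-4)^2(c+3)\ge6$.

\medskip
\textbf{Step 3. The case $\nu>\frac25$.}
Take $k=2$. In the variable $s$,
\[
 \int_0^1|y|^2ds=|y|^2\big|_{s=0}+\int_0^1(1-s)\,\partial_s|y|^2\,ds\le|y|^2\big|_{s=0}+\frac12\int_0^1|y|^2ds+2\int_0^1(1-s)^2|\partial_sy|^2ds .
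\]
Hence the first integral in \eqref{multiplier} is
\[
 2|y|^2\big|_{s=0}-\int_0^1|y|^2ds\ge-4\int_0^1(1-s)^2|\partial_sy|^2ds=-\frac2\nu\int_0^\infty\frac{(1-s)^2}s|y'|^2dr .
\]
It remains to prove $\Gamma_2'/(gV\Gamma_2)>2/\nu$. By the mean value theorem, $\frac2{z-1}\ge z^{\nu-1}\alpha\ge s^2\alpha$. Moreover, $3-p=(p-1)\nu$, $\frac{2\nu}\epsilon\ge20$, and $gV\le p(p-1)\epsilon\alpha$ by \eqref{Vbound}. Thus \eqref{Gamma} gives
\[
 \frac{\Gamma_2'}{gV\Gamma_2}>\frac1{2\nu p}\Big(\frac{2\nu}\epsilon(\nu+s^2)+\frac{1-s}s\Big)\ge\frac1{2\nu p}\Big(7+20s^2+\frac1s\Big)\ge\frac6{\nu p}>\frac2\nu,
\]
where we used $20s^2+\frac1s\ge3\cdot5^{1/3}>5$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:spec}]
Let first $g=1$ and $\Re\lambda\ge0$. A nonzero solution of \eqref{mode} satisfies $|\phi|\le\hK(0)V|\phi|$. Both sides have the same pairing with $Q^p$, so equality holds. By \eqref{kernel}, it follows that $\Re\lambda=0$, that $|\phi|>0$, and that the phase of $e^{-\lambda d(\xi,\xi')}\phi(\xi')$ does not depend on $\xi'$, for any $\xi$. Thus $\lambda=0$ and $\phi$ has constant phase. Applying this to the solution $\phi-cQ$ with $\langle Q^p,\phi-cQ\rangle=0$ gives $\phi=cQ$. Since $\hK'(0)$ has a negative kernel, the characteristic value $0$ has multiplicity one.

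Let $N(g)$ be the total multiplicity in $\{\Re\lambda>0\}$. We have just shown that $N(g)\le1$ for $g$ near $1$. By Lemmas~\ref{lem:nonradial}, \ref{lem:radial0} and~\ref{lem:radial}, there is no characteristic value on the imaginary axis for $1<g<p$. So $N\le1$ on this interval. Characteristic values in the open half plane persist under small changes of $g$, and hence $N(p)\le1$.

For real $\lambda\ge0$, the operator $p\hK(\lambda)V$ is compact and has a positive kernel. Its spectral radius is continuous in $\lambda$, is at least $p$ for $\lambda=0$, and tends to zero. It therefore equals one for some $\lambda_0>0$, and the Krein--Rutman theorem provides $\phi_0>0$. This accounts for $N(p)$. On the imaginary axis, the three lemmas leave only $\lambda=0$ with $\ell=1$. The regular solution of \eqref{yeq} is unique up to a factor, so the solution space is spanned by $\phi_1,\phi_2,\phi_3$. The pole is simple by Lemma~\ref{lem:drag}.
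\end{proof}

\subsection{Growth estimates}\label{ssec:growth}
We decrease $\eta$ so that $\eta<\lambda_0$, and so that $0$ and $\lambda_0$ are the only characteristic values for $g=p$ in $\{\Re\lambda\ge-\eta\}$. Put $\gamma_0:=\lambda_0-\eta$. By Lemma~\ref{lem:local}(1), $\cL$ is invertible on the functions that vanish for $\tau<0$ and lie in every $L^q_T$.

\begin{proposition}\label{prop:growth}
Let $\gamma\in\{-\eta,\gamma_0\}$. There are a bounded operator $\mathcal R$ on $\Y_\gamma$ and bounded functionals $c_j$ on $\Y_\gamma$ such that, for $h\in\Y_\gamma$ and $\tau\ge0$,
\[
 \cL^{-1}h=\mathcal Rh+c_0(h)e^{\lambda_0\tau}\phi_0+\sum_{j=1}^3c_j(h)\phi_j .
\]
The sum is absent for $\gamma=\gamma_0$. Up to a positive factor, $c_0(h)=\int_0^\infty e^{-\lambda_0\tau}\langle V\phi_0,h(\tau)\rangle\,d\tau$.
\end{proposition}

\begin{proof}
We use the operator-valued Wiener lemma \cite{BP}: if $k$ is a Bochner integrable function on $\RR$ with values in the bounded operators on a Banach space, and $I-\widehat k$ is invertible at every real frequency, then $(I-\widehat k)^{-1}-I$ is the Fourier transform of another such function. Apply this to $k=pe^{-\gamma\tau}K(\tau)V$, extended by zero, for any $\gamma\ge-\eta$ other than $0$ and $\lambda_0$. We obtain a kernel $R_\gamma$, with $e^{-\gamma\tau}R_\gamma$ integrable on $\RR$, whose two-sided Laplace transform equals $(I-p\hK(\lambda)V)^{-1}-I$ on the line $\Re\lambda=\gamma$. By Minkowski's inequality, $\mathcal Rh:=1_{\{\tau\ge0\}}(h+R_\gamma*h)$ is bounded on $\Y_\gamma$.

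For large $\gamma'$ the kernel $R_{\gamma'}$ is given by the Neumann series, so $\cL^{-1}h=h+R_{\gamma'}*h$. Test with smooth functions of compact support in $\tau$, and shift the contour in the inversion formula from $\Re\lambda=\gamma'$ to $\Re\lambda=\gamma$. Since the poles are simple, $R_{\gamma'}(\tau)-R_\gamma(\tau)$ is the sum of $e^{\lambda\tau}$ times the residue over the poles $\lambda$ that are crossed. The residue at $0$ has range spanned by $\phi_1,\phi_2,\phi_3$. The residue at $\lambda_0$ is $\phi_0\langle V\phi_0,\cdot\rangle$ divided by $-p\langle V\phi_0,\hK'(\lambda_0)V\phi_0\rangle>0$.
\end{proof}

\section{The nonlinear equation}\label{sec:nonlinear}

In Sections~\ref{ssec:manifold} and~\ref{ssec:sides} we consider \eqref{inteq} for $h\in\Y_{-\eta}$, so that solutions vanish for $\tau<0$. The function $1_{\{\tau\ge0\}}Q_a$ is the solution for $h=k_a$, where
\[
 k_a(\tau):=\int_\tau^\infty K(\sigma)Q_a^p\,d\sigma>0\qquad(\tau\ge0).
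\]
By Lemma~\ref{lem:K}, $a\mapsto k_a$ is a $C^1$ map into $\Y_{-\eta}$. Note that $c_0(k_0)>0$.

\subsection{The stable manifold}\label{ssec:manifold}

\begin{proposition}\label{prop:manifold}
The map $\Psi\colon\Y_{-\eta}\times\RR^3\times\RR\to\Y_{-\eta}$,
\[
 \Psi(z,a,\mu):=z-K*\big(f(Q_a+z)-f(Q_a)\big)+k_a+\mu k_0,
\]
is a $C^1$ diffeomorphism from a neighborhood of $0$ onto a neighborhood of $k_0$. The last component $\mu(h)$ of its inverse satisfies $D\mu(k_0)=c_0/c_0(k_0)$. For $h=\Psi(z,a,0)$, the solution of \eqref{inteq} is $Q_a+z$ on $\{\tau\ge0\}$.
\end{proposition}

\begin{proof}
Since $p>2$, the map $f\colon L^q(C_0)\to L^{q'}(C_0)$ is $C^2$, and its second derivative is bounded and uniformly continuous on bounded sets. Together with \eqref{slab}, this shows that $\Psi$ is $C^1$. By \eqref{boost}, $\partial_{a^j}k_a|_{a=0}=\cL(1_{\{\tau\ge0\}}\phi_j)$. Thus
\[
 D\Psi(0)(z,a,\mu)=\cL\Big(z+1_{\{\tau\ge0\}}\sum_{j=1}^3a^j\phi_j\Big)+\mu k_0 .
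\]
By Proposition~\ref{prop:growth}, the equation $D\Psi(0)(z,a,\mu)=h$ has the unique solution
\[
 \mu=\frac{c_0(h)}{c_0(k_0)},\qquad a^j=c_j(h-\mu k_0),\qquad z=\mathcal R(h-\mu k_0).
\]
So the inverse function theorem applies. The last statement is the definition of $\Psi$.
\end{proof}

\subsection{The two sides of the manifold}\label{ssec:sides}
We need two auxiliary results. The first says that the linear instability is robust.

\begin{lemma}\label{lem:unstable}
There is $\delta_0>0$ with the following property. Let $\|k-k_0\|_{-\eta}\le\delta_0$, and let $v$ be the solution of $v=k+K*((pV+E)v)$ that vanishes for $\tau<0$.
\begin{enumerate}
\item If $\|E\|_{L^{q/(p-1)}(C_j)}\le\delta_0$ for all $j\ge0$, then $v\notin\Y_{\gamma_0}$.
\item If $\|E\|_{L^{q/(p-1)}(C_j)}\le\delta_0e^{-\eta j}$ for all $j\ge0$, then $v-c\,1_{\{\tau\ge0\}}e^{\lambda_0\tau}\phi_0\in\Y_{\gamma_0}$ for some $c>0$.
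\end{enumerate}
\end{lemma}

\begin{proof}
We have $v=\cL^{-1}(k+K*(Ev))$. In case (1), $K*(E\,\cdot)$ has norm $O(\delta_0)$ on $\Y_{\gamma_0}$, by \eqref{slab}. If $v\in\Y_{\gamma_0}$, Proposition~\ref{prop:growth} gives $c_0(k+K*(Ev))=0$, and then $\|v\|_{\gamma_0}\lesssim1$. So $c_0(k_0)=O(\delta_0)$, which is false for small $\delta_0$.

In case (2), $K*(E\,\cdot)$ maps $\Y_{\lambda_0}$ to $\Y_{\gamma_0}$ with norm $O(\delta_0)$, and $\cL^{-1}$ maps $\Y_{\gamma_0}$ boundedly to $\Y_{\lambda_0}$. A Neumann series gives $\|v\|_{\lambda_0}\lesssim1$. The claim follows with $c=c_0(k_0)+O(\delta_0)$.
\end{proof}

\begin{lemma}\label{lem:liouville}
The functions $K*F$ with $0\le F\le Q^p$ on $\RR\times\HH$ form a relatively compact subset of $C(\RR,L^q(\HH))$, with the topology of locally uniform convergence. If $w=K*w^p$ on $\RR\times\HH$, $0\le w\le Q$ and $w\neq Q$, then $\|w(\tau)\|_{L^q}\to0$ as $\tau\to\infty$.
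\end{lemma}

\begin{proof}
We have $K*F=(KV)*(F/V)$ with $0\le F/V\le Q$, and $KV$ is Bochner integrable with values in the compact operators. So the first claim follows from the Arzel\`a--Ascoli theorem. For the second, consider
\[
 I_w(\tau):=\int_{-\infty}^\tau\langle k_0(\tau-\sigma),w(\sigma)^p\rangle\,d\sigma\ge0 .
\]
Since $k_0(0)=Q$ and $k_0'=-KQ^p$,
\[
 I_w'=\langle Q,w^p\rangle-\langle Q^p,w\rangle=-\int_\HH Qw\,(Q^{p-1}-w^{p-1})\le0 .
\]
Let $\bar w$ be a limit of translates $w(\tau_n+\cdot)$ with $\tau_n\to\infty$. Then $\bar w=K*\bar w^p$, and $I_{\bar w}$ is constant. This constant is smaller than $I_Q$, because $w\neq Q$. Thus $\bar w(Q-\bar w)=0$ and $\bar w\ne Q$. In particular $\bar w^p=V\bar w$, so both $\bar w$ and $Q-\bar w$ are nonnegative solutions of $v=K*(Vv)$.

The convolution of the retarded fundamental solution on $\RR^{1+3}$ with itself is a positive constant inside the light cone. Iterating the equation once, we see that a nonzero solution $v\ge0$ is positive almost everywhere in the future of some point. Any two such futures intersect in an open set. Hence $\bar w=0$.
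\end{proof}

\begin{proposition}\label{prop:sides}
Let $h$ be sufficiently close to $k_0$ in $\Y_{-\eta}$. If $\mu(h)>0$, then \eqref{inteq} has no global solution. If $\mu(h)<0$, it has a global solution, which lies in $\Y_{-\eta}$.
\end{proposition}

\begin{proof}
Write $h=\Psi(z,a,0)+\mu k_0$. Boosts preserve the equation and all norms. After a boost we may therefore assume that $h=\tilde h+\mu k$, where $k=k_{-a}>0$ is close to $k_0$, and where $\tilde h$ has the solution $\tilde w=Q+z$ with $\|z\|_{-\eta}$ small. If $h$ has a global solution $w$, then $v:=(w-\tilde w)/\mu$ satisfies
\begin{equation}\label{diff}
 v=k+K*(Pv),\qquad P:=\int_0^1f'\big(\tilde w+s(w-\tilde w)\big)ds\ge0 .
\end{equation}

\medskip
\textbf{Step 1. Blowup.}
Let $\mu>0$, and suppose that $w$ is global. Then $w\ge\tilde w$, so $P\ge p\tilde w_+^{p-1}$. By Lemma~\ref{lem:local}(1), $v$ is bounded below by the solution of \eqref{diff} with $p\tilde w_+^{p-1}$ in place of $P$. Lemma~\ref{lem:unstable}(2) applies to this solution, because $|\tilde w_+^{p-1}-V|\lesssim(Q+|z|)^{p-2}|z|$. It follows that
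\begin{equation}\label{unbounded}
 \int_{C_j\cap\{r<1\}}|w|^p\to\infty\qquad(j\to\infty).
\end{equation}
Let $\varphi$ be the fourth power of a fixed cutoff function which equals one on $C_0\cap\{r<1\}$, translated by $j$ in $\tau$. Then $|((\partial_\tau+\nu)^2+D^2)\varphi|\lesssim\varphi^{1/2}\le\varphi^{1/p}$, and \eqref{inteq} gives
\[
 \int f(w)\varphi=\int(w-h)\big((\partial_\tau+\nu)^2+D^2\big)\varphi\lesssim1+\Big(\int|w|^p\varphi\Big)^{1/p}.
\]
Since $f(w)=|w|^p-2w_-^p$ and $w_-\le|z|$, the integral $\int|w|^p\varphi$ is bounded uniformly in $j$. This contradicts \eqref{unbounded}.

\medskip
\textbf{Step 2. Global existence.}
Let $\mu<0$. Then $-h_-\le h\le\tilde h$, and $\|h_-\|_{-\eta}\le\|h-k_0\|_{-\eta}$ is small. By Lemma~\ref{lem:local}(3) and (4), $w$ is global and
\begin{equation}\label{sandwich}
 \underline w\le w\le Q+z,\qquad\|\underline w\|_{-\eta}\le2\|h-k_0\|_{-\eta}.
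\end{equation}
In particular, $v\in\Y_0\subseteq\Y_{\gamma_0}$. By Lemma~\ref{lem:unstable}(1), $P-pV$ has norm larger than $\delta_0$ on some $C_j$. Since $z$ is small, there is a constant $\delta_1>0$, independent of $h$, such that
\begin{equation}\label{exit}
 \|w-Q\|_{L^q(C_j)}\ge\delta_1\qquad\text{for some }j\ge0 .
\end{equation}

\medskip
\textbf{Step 3. Dispersion.}
Suppose that the second claim fails. Then there are $h_n\to k_0$ as in Step~2 with solutions $w_n\notin\Y_{-\eta}$. Choose $j_n$ as in \eqref{exit}. By Lemma~\ref{lem:local}(2), $j_n\to\infty$. By \eqref{sandwich}, $w_n$ differs from $\min((w_n)_+,Q)$ by a term that tends to zero in $\Y_{-\eta}$. The equation and the compactness in Lemma~\ref{lem:liouville} thus show that a subsequence of $w_n(j_n+\cdot)$ converges in $L^q(C_i)$ for every $i\in\mathbb Z$. The limit satisfies $w_\infty=K*w_\infty^p$ and $0\le w_\infty\le Q$, and $w_\infty\ne Q$ by \eqref{exit}. Hence $w_\infty(\tau)\to0$ as $\tau\to\infty$.

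For $l\in\mathbb N$, the function $1_{\{\tau\ge0\}}w_n(j_n+l+\cdot)$ solves \eqref{inteq} with a new inhomogeneous term. By \eqref{slab}, the $\Y_{-\eta}$ norm of this term is bounded by a constant times
\[
 e^{-\eta j_n}+\sum_{i\ge1}e^{-2\eta i}\,\|w_n\|^p_{L^q(C_{j_n+l-i})} .
\]
This is small if we choose first $l$ and then $n$ large. By Lemma~\ref{lem:local}(4), $w_n\in\Y_{-\eta}$, a contradiction.
\end{proof}

\subsection{Evolution for compactly supported data: Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textbf{Step 1. The data of $U$.}
Let $\Omega:=\{t\ge1\}=\{\tau\ge-\log\cosh r\}\subseteq\RR\times\HH$. The function $1_\Omega Q$ lies in every $L^q_T$, since $Q^q\sinh^2r$ decays exponentially. It solves \eqref{inteq} with
\[
 h=h_*:=1_\Omega\,K*(1_{\Omega^c}Q^p).
\]
We have $0\le h_*\le1_\Omega Q$, and $h_*\le k_0$ for $\tau\ge0$. So $h_*\in\X$. Moreover, $h_*$ is positive on $\Omega\cap\{t-|x|<2\}$.

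For $h$ near $h_*$ in $\X$, Lemma~\ref{lem:local}(2) gives a solution $w\in L^q_0$. Put
\[
 \cT(h):=1_{\{\tau\ge0\}}\big(h+K*(1_{\{\tau<0\}}f(w))\big).
\]
By \eqref{slab}, $\cT$ is a $C^1$ map into $\Y_{-\eta}$, and $\cT(h_*)=k_0$. The function $h$ has a global solution if and only if $\cT(h)$ has one, and the two solutions agree for $\tau\ge0$. Let $\Theta_*:=\mu\circ\cT$. Lemma~\ref{lem:local}(1) gives $D\cT(h_*)h_*\ge1_{\{\tau\ge0\}}h_*$. By Propositions~\ref{prop:manifold} and~\ref{prop:growth}, it follows that
\[
 \Theta_*(h_*)=0,\qquad D\Theta_*(h_*)h_*>0 .
\]
Fix an open ball $\mathcal B\subseteq\X$ about $h_*$ on which $D\Theta_*(h)h>0$ and Proposition~\ref{prop:sides} applies to $\cT(h)$. Fix $\delta>0$ with $(1\pm\delta)h_*\in\mathcal B$. Then $\pm\Theta_*((1\pm\delta)h_*)>0$.

\medskip
\textbf{Step 2. Approximation by smooth data.}
Choose $F_n\ge0$, smooth and compactly supported in the open set $\Omega^c$, which increase to $1_{\Omega^c}Q^p$. By dominated convergence and \eqref{slab}, $h_n:=1_\Omega\,K*F_n$ tends to $h_*$ in $\X$. In the original variables, $K*F_n$ is a smooth free wave for $t\ge1$ which vanishes near the boundary of the light cone. Thus $h_n=h[\bu_n]$ for some smooth $\bu_n\in\cH_{R_n}$ with $R_n<1$. Fix $n$ so large that $(1\pm\delta)h_n\in\mathcal B$ and $\pm\Theta_*((1\pm\delta)h_n)>0$, and define
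\[
 R:=R_n,\qquad\cU:=\{\bu\in\cH_R\,|\,h[\bu]\in\mathcal B\},\qquad\Theta(\bu):=\Theta_*(h[\bu]).
\]
By Lemma~\ref{lem:data}, $\cU$ is open, $\Theta$ is $C^1$, and $D\Theta(\bu)\bu>0$. Hence $\cM$ is a $C^1$ manifold of codimension one. By the intermediate value theorem, it contains a multiple of $\bu_n$.

\medskip
\textbf{Step 3. The three cases.}
If $\Theta(\bu)=0$, then $w$ is global and $1_{\{\tau\ge0\}}(w-Q_a)\in\Y_{-\eta}$, by Proposition~\ref{prop:manifold}. The rapidity is unique because $a\mapsto Q_a$ is injective. By Proposition~\ref{prop:sides}, $w$ is global with $1_{\{\tau\ge0\}}w\in\Y_{-\eta}$ if $\Theta(\bu)<0$, and there is no global solution if $\Theta(\bu)>0$. In view of Lemma~\ref{lem:data} and \eqref{measure}, these are the statements (1)--(3).
\end{proof}

\end{document}
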